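\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[a4paper,margin=2.4cm]{geometry}

\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\Q{{\mathbb Q}}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Int}{Int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Embeddability of complexes is decidable\\ up to two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first new case of our main result reads as follows.

{\it There is an algorithm which, given a 4-dimensional simplicial complex, either constructs a PL embedding of the complex into $\R^7$, or certifies that it has no PL embedding into $\R^5$.}

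We prove this for $k$-dimensional complexes, $\R^{d+2}$ and $\R^d$, whenever $d>k$.
The least $d>k$ for which a given complex embeds into $\R^d$ is known to be non-computable.
It follows that this number can be computed with an error of at most 1.
Earlier algorithms left about $k/2$ possible values.
\end{abstract}

\noindent
{\em MSC 2020}: 57Q35, 57R67, 55P62, 68U05.

\noindent
{\em Keywords:} embedding, embedding dimension, algorithm, dual cell, surgery.

\section{Introduction and main result}\label{s:mr}

We first recall what is known about algorithms for embeddability (Theorem \ref{t:known}).
Then we state the main result (Theorem \ref{t:main}) and deduce it from a homotopy-theoretic test for embeddability (Theorem \ref{t:dual}).

By a {\bf complex} we mean a non-empty finite simplicial complex, and by a {\bf $k$-complex} one of dimension at most $k$.
The empty set counts as a face, and $|\sigma|$ is the number of vertices of a face $\sigma$.
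All embeddings and manifolds are piecewise linear (PL).

\begin{theorem}\label{t:known}
(a) For $2d\ge3k+3$ embeddability of $k$-complexes into $\R^d$ is decidable \cite{We67, CKV}.

(b) For $d=k+1\ge5$ it is undecidable \cite{MTW}.

(c) For $d\ge\max\{4,k\}$ and $2d<3k+3$ it is NP-hard \cite{MTW}.
\end{theorem}

Undecidability for $8\le d\le\frac{3k+1}2$ was claimed in \cite{FWZ}.
That argument has a gap \cite[\S3]{Sk20e}.
It needs a certain linking number to be $\pm1$, while Karasev and Skopenkov \cite{KS20} showed that for almost embeddings this number takes all odd values.

We approach the range $2d<3k+3$ from the positive side.
Whatever undecidability there is in this range, it disappears when two extra dimensions are allowed.

\begin{theorem}\label{t:main}
There is an algorithm which, given a complex $K$ and an integer $d>\dim K$,

$\bullet$ either constructs an embedding $K\to\R^{d+2}$,

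$\bullet$ or correctly reports that there is no embedding $K\to\R^d$.
\end{theorem}

Denote by $\emb K$ the least $d>\dim K$ such that $K$ embeds into $\R^d$.

\begin{corollary}\label{c:main}
(a) There is an algorithm which, given a complex $K$, finds an integer differing from $\emb K$ by at most 1.

(b) There is a computable function $b$ with the following property.
If a complex $K$ with at most $r$ faces embeds into $\R^d$ and $d>\dim K$, then the $b(r)$-th barycentric subdivision of $K$ has an embedding into $\R^{d+2}$ which is linear on every simplex.
\end{corollary}

By Theorem \ref{t:known}.b the error in (a) is the least possible, and (b) is false with $\R^d$ in place of $\R^{d+2}$, cf. \cite[Theorem 2.1]{FK}.
For comparison, Theorem \ref{t:known}.a does not distinguish the values of $\emb K$ between $k+1$ and $\frac{3k+3}2$.

Let $K$ be a $k$-complex and $n\ge k+3$.
An {\bf $n$-dual} of $K$ is a CW complex $X$ formed by a point $*$ and one cell $e_\sigma$ of dimension $n-|\sigma|$ for each face $\sigma$ of $K$, such that

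$\bullet$ the cell $e_\sigma$ is attached to $X_{>\sigma}:=*\cup\bigcup_{\tau\supsetneq\sigma}e_\tau$;

$\bullet$ the incidence number of $e_\sigma$ and $e_\tau$ is $\pm1$ whenever $\tau\supset\sigma$ and $|\tau|=|\sigma|+1$.

Put $X_\sigma:=X_{>\sigma}\cup e_\sigma$, so that $X_\emptyset=X$.
There are no 1-cells, so every $X_\sigma$ and $X_{>\sigma}$ is simply connected.
A map or a homotopy from a dual $X$ to a dual $Z$ is {\bf admissible} if it takes $*$ to $*$ and every $X_\sigma$ to $Z_\sigma$.
The {\it degree on $e_\sigma$} of an admissible map is the degree of the induced map of spheres $X_\sigma/X_{>\sigma}\to Z_\sigma/Z_{>\sigma}$.
A {\bf doubling} of $X$ is an admissible map $X\to X$ of degree 2 on every $e_\sigma$.

\begin{theorem}[proved in \S\S\ref{s:nec}--\ref{s:sur}]\label{t:dual}
Let $K$ be a $k$-complex and $n\ge k+3$.

(a) If $K$ has an $n$-dual, then $K$ embeds into $\R^n$.

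(b) If $K$ embeds into $\R^{n-1}$, then $K$ has an $n$-dual.

(c) If $K$ embeds into $\R^{n-2}$, then $K$ has an $n$-dual with a doubling.

(d) There is an algorithm which, given $K$ and $n$, decides whether $K$ has an $n$-dual with a doubling.
\end{theorem}

{\it Comment.}
When a dual is built cell by cell, there are usually infinitely many choices for an attaching map, because Whitehead products can be added to it.
These integer parameters are as hard to control as the linking numbers of \cite{KS20}.
A doubling multiplies homology classes by 2, but Whitehead products by $4,8,\ldots$
This leaves finitely many choices.

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:main} modulo Theorem \ref{t:dual}]
Apply (d) for $n=d+2$.
If the answer is `no', then by (c) $K$ does not embed into $\R^d$.
If the answer is `yes', then by (a) $K$ embeds into $\R^{d+2}$.
So some iterated barycentric subdivision of $K$ has an embedding which is linear on simplices and takes vertices to rational points.
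We find it by exhaustive search.
This proves Theorem \ref{t:main}.

For Corollary \ref{c:main}.a find the least $n\ge\dim K+3$ for which the answer is `yes'.
By (a) and (c) it exists and $n-2\le\emb K\le n$. Output $n-1$.

In Corollary \ref{c:main}.b we may assume that $d\le r$, because $K$ embeds linearly into $\R^r$.
Run the algorithm of Theorem \ref{t:main} on the finitely many remaining pairs $(K,d)$, and let $b(r)$ be the largest number of subdivisions used.
\end{proof}

\subsection*{Open problems}

\begin{problem}
Does Theorem \ref{t:main} hold with $d+1$ in place of $d+2$?
\end{problem}

We also do not know

$\bullet$ whether for fixed $d$ one can choose between the two outcomes of Theorem \ref{t:main} in polynomial time (our proof gives no useful bound on the running time);

$\bullet$ whether Theorem \ref{t:main} has an analogue for almost embeddings, cf. \cite[Problem 1.5]{KS20}.

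\subsection*{Relation to earlier work}

\begin{remark}
(a) Theorem \ref{t:known}.a rests on the deleted product criterion \cite{We67}.
That criterion is incomplete in the range of Theorem \ref{t:known}.c \cite{SS92, SSS}, and we do not use it.
For algorithmic results on immersions and embeddings of manifolds see \cite{MW}.

(b) Theorem \ref{t:dual}.a is a version for arbitrary complexes of Browder's embedding theorem \cite{Br68} and of the Browder--Casson--Sullivan--Wall theorem \cite[\S11]{Wa70}.
If $K$ is a manifold, then $X_{>\emptyset}$ plays the role of the Thom space of a normal fibration, and the attaching map of $e_\emptyset$ that of a normal invariant.
Desuspensions of the Spanier--Whitehead dual were used to construct embeddings {\it up to homotopy type} in \cite{Co69, CW78}; see also the unlinked Poincar\'e embeddings of \cite{Kl17}.
To embed $K$ itself we keep track of all the subcomplexes $X_\sigma$, and do surgery face by face.
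The technique of manifolds dissected over a complex comes from \cite{Co67, BRS}.

(c) Using the eigenvalues of a self-map to rigidify a rational homotopy type goes back to Sullivan \cite[\S12]{Su77}.
Lemma \ref{l:weight} is a standard instance of this idea.
\end{remark}

\section{Proof of Theorem \ref{t:dual}.bc}\label{s:nec}

A {\it weak $n$-dual} of $K$ is a finite CW complex $W$ with one vertex $*$ and no 1-cells, whose other cells are labeled by faces of $K$ so that the following holds.
Let $W_\sigma$ (respectively, $W_{>\sigma}$) be the union of $*$ and the cells whose labels contain (respectively, strictly contain) $\sigma$.

(W1) Every $W_\sigma$ is a subcomplex.

(W2) The group $H_i(W_\sigma,W_{>\sigma})$ is $\Z$ for $i=n-|\sigma|$, and is zero for other $i$.

(W3) If $\tau\supset\sigma$ and $|\tau|=|\sigma|+1$, then the composition
$$H_{n-|\sigma|}(W_\sigma,W_{>\sigma})\overset\partial\to H_{n-|\tau|}(W_{>\sigma})\to H_{n-|\tau|}(W_\tau/W_{>\tau})$$
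is an isomorphism. The second map collapses all the cells whose label is not $\tau$.

Admissible maps are defined as before.
A {\it doubling} of $W$ is an admissible self-map acting on the groups of (W2) as multiplication by 2.

\begin{lemma}\label{l:weak}
Let $n\ge\dim K+3$.
If $K$ has a weak $n$-dual $W$, then $K$ has an $n$-dual $X$.
If $W$ has a doubling, then so does $X$.
\end{lemma}

\begin{proof}
We construct $X$ and an admissible map $h:X\to W$ inducing isomorphisms $H_*(X_\sigma,X_{>\sigma})\to H_*(W_\sigma,W_{>\sigma})$, by descending induction on $|\sigma|$.

Suppose this is done for all $\tau\supsetneq\sigma$.
Filtering by the size of labels we see that $h:X_{>\sigma}\to W_{>\sigma}$ is an isomorphism in homology.
Both spaces are simply connected, so $h$ is a homotopy equivalence between them.
Let $i:=n-|\sigma|$.
By (W2) and the relative Hurewicz theorem a generator of $H_i(W_\sigma,W_{>\sigma})$ is represented by a map $u:(D^i,S^{i-1})\to(W_\sigma,W_{>\sigma})$.
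After a homotopy of $u$ we have $u|_{S^{i-1}}=h\circ a$ for some $a:S^{i-1}\to X_{>\sigma}$.
Attach $e_\sigma$ by $a$, and extend $h$ by $u$.
The incidence numbers are $\pm1$ by (W3).

Let $\chi$ be a doubling of $W$.
Every map $h:X_\sigma\to W_\sigma$ is a homotopy equivalence.
Hence we can construct, cell by cell in the same order, an admissible map $\psi:X\to X$ and an admissible homotopy $h\psi\simeq\chi h$.
Then $\psi$ is a doubling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dual}.bc]
Suppose that $K$ embeds into $\R^d$ and $d>k$.
Triangulate $S^d$ so that a subdivision $K'$ of $K$ is a subcomplex.
The cell of $S^d$ dual to a non-empty simplex $\rho$ has dimension $d+1-|\rho|$.
The cells dual to the simplices outside $K'$ form a non-empty subcomplex $T$ of the dual cell decomposition.
Let
$$W:=D^{d+1}/T,\quad\text{where}\quad T\subset S^d=\partial D^{d+1}.$$
Besides $*$, the complex $W$ has one cell of dimension $d+1-|\rho|\ge d-k$ for each face $\rho$ of $K'$; the interior of $D^{d+1}$ corresponds to $\rho=\emptyset$.
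The reduced cellular chain complex of $W$ is the augmented cochain complex of $K'$, with the degrees reversed.

Label the cell corresponding to $\rho$ by the least face of $K$ containing $\rho$.
Then (W1) holds.
For $\sigma\ne\emptyset$ we have $H_i(W_\sigma,W_{>\sigma})\cong H^{d-i}(\sigma,\partial\sigma)$, and there is exactly one cell with label $\emptyset$.
So (W2) holds for $n=d+1$.
The map of (W3) is, up to sign, the coboundary $H^{\dim\sigma}(\sigma,\partial\sigma)\to H^{\dim\tau}(\tau,\partial\tau)$, or the augmentation if $\sigma=\emptyset$.
So (W3) holds as well.

If $d=n-1$, then $d-k\ge2$, so $W$ is a weak $n$-dual.
If $d=n-2$, then the reduced suspension $S^1\wedge W$ is a weak $n$-dual.
It has a doubling induced by a map $S^1\to S^1$ of degree 2.
In both cases we finish by Lemma \ref{l:weak}.
\end{proof}

\section{Proof of Theorem \ref{t:dual}.d}\label{s:alg}

\begin{lemma}\label{l:weight}
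Let $Z$ be a finite simply connected CW complex, and let $\varphi:Z\to Z$ act on $\widetilde H_*(Z;\Q)$ as multiplication by 2.
Let $\Gamma_i$ be the kernel of the Hurewicz map $\pi_i(Z)\to H_i(Z)$.
Then $\varphi_*-2:\Gamma_i\to\Gamma_i$ has finite kernel and finite cokernel.
\end{lemma}

\begin{proof}
We use the minimal Quillen model of $Z$ \cite[\S22, \S24]{FHT}.
This is the free graded Lie algebra $L$ on a graded vector space $V$ with $V_j=\widetilde H_{j+1}(Z;\Q)$, with a differential whose image lies in $[L,L]$.
We have $H_j(L)\cong\pi_{j+1}(Z)\otimes\Q$, and the projection $L\to L/[L,L]=V$ induces the Hurewicz map.
The map $\varphi$ is represented by an endomorphism of $L$ inducing multiplication by 2 on $L/[L,L]$.

This endomorphism multiplies a bracket of length $w$ by $2^w$ modulo longer brackets.
Also $L$ is finite-dimensional in each degree.
So 2 is not an eigenvalue on $[L,L]$.
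The space $\Gamma_i\otimes\Q$ is the image of $H_{i-1}([L,L])$ in $H_{i-1}(L)$.
Hence $\varphi_*-2$ is invertible on $\Gamma_i\otimes\Q$.
The lemma follows because $\Gamma_i$ is finitely generated.
\end{proof}

Number the faces of $K$ as $\sigma_1,\ldots,\sigma_r=\emptyset$ so that their sizes do not increase.
A {\it $j$-stage} is a pair $(X,\psi)$ defined in the same way as an $n$-dual with a doubling, except that $X$ has only the cells $*,e_{\sigma_1},\ldots,e_{\sigma_j}$.
A $j$-stage $(Z,\varphi)$ {\it represents} a $j$-stage $(X,\psi)$ if there are an admissible map $h:X\to Z$ of degree $\pm1$ on every cell, and an admissible homotopy $h\psi\simeq\varphi h$.

\begin{lemma}\label{l:list}
Given $K$, $n$ and $j$, one can compute a finite list of $j$-stages such that every $j$-stage is represented by a member of the list.
\end{lemma}

Theorem \ref{t:dual}.d follows: $K$ has an $n$-dual with a doubling if and only if the list for $j=r$ is non-empty.

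\begin{proof}[Proof of Lemma \ref{l:list}: construction of the list]
For $j=0$ the list consists of the point.
Suppose that the list for $j-1$ is constructed.
Let $\sigma:=\sigma_j$ and $i:=n-|\sigma|$.
For each member $(Z,\varphi)$ of that list we do the following.

The complex $Z_{>\sigma}$ is simply connected and has dimension less than $i$.
The cell $e_\tau$ is the only cell of its dimension in $Z_\tau$.
Hence $\varphi$ acts on the reduced cellular chains of $Z_{>\sigma}$ as multiplication by 2.
So Lemma \ref{l:weight} applies to $Z_{>\sigma}$.

Let $A$ be the set of all $\alpha\in\pi_{i-1}(Z_{>\sigma})$ such that

$\bullet$ the Hurewicz image of $\alpha$ is a cellular cycle with coefficient $\pm1$ on every $(i-1)$-cell;

$\bullet$ $\varphi_*\alpha=2\alpha$.

There are finitely many possible Hurewicz images.
Two elements of $A$ with the same image differ by an element of $\Gamma_{i-1}$ killed by $\varphi_*-2$.
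So $A$ is finite.
Since $H_i(Z_{>\sigma})=0$, the subgroup $(\varphi_*-2)\pi_i(Z_{>\sigma})$ has finite index in $\pi_i(Z_{>\sigma})$.
Let $G$ be a set of representatives of its cosets.

For each $\alpha\in A$ let $Z^\alpha:=Z\cup_\alpha e_\sigma$.
Since $\varphi_*\alpha=2\alpha$, the map $\varphi$ has an admissible extension to $Z^\alpha$ of degree 2 on $e_\sigma$.
Fix one such extension $\varphi^\alpha$.
For $\gamma\in\pi_i(Z_{>\sigma})$ define $\varphi^\alpha+\gamma$ by pinching off an $i$-sphere in the interior of $e_\sigma$, mapping this sphere by $\gamma$, and the rest by $\varphi^\alpha$.
The new list consists of the $j$-stages
$$(Z^\alpha,\varphi^\alpha+\gamma)\quad\text{for all}\quad(Z,\varphi),\quad\alpha\in A,\quad\gamma\in G.\qedhere$$
\end{proof}

\begin{proof}[Proof that every $j$-stage $(X,\psi)$ is represented]
The $(j-1)$-stage obtained by deleting $e_\sigma$ is represented by a member $(Z,\varphi)$ of the old list.
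Let $h$ and $H$ be the corresponding map and homotopy.
Let $a\in\pi_{i-1}(X_{>\sigma})$ be the attaching class of $e_\sigma$.
It is the boundary of a generator of $\pi_i(X_\sigma,X_{>\sigma})\cong H_i(X_\sigma,X_{>\sigma})\cong\Z$, and $\psi$ acts on this group as multiplication by 2.
Hence $\psi_*a=2a$.
Therefore $\alpha:=h_*a\in A$, and $h$ extends to an admissible map $h':X\to Z^\alpha$ of degree 1 on $e_\sigma$.

For $\beta,\gamma\in\pi_i(Z_{>\sigma})$ define $h'+\beta$ by pinching as above.
Let $o(\beta,\gamma)\in\pi_i(Z^\alpha_\sigma)$ be the obstruction to extending $H$ over $e_\sigma\times I$ to an admissible homotopy
$$(h'+\beta)\circ\psi\ \simeq\ (\varphi^\alpha+\gamma)\circ(h'+\beta).$$
Both sides have degree 2 on $e_\sigma$.
So $o(\beta,\gamma)$ goes to zero in $\pi_i(Z^\alpha_\sigma,Z_{>\sigma})\cong\Z$.
Hence $o(0,0)=\iota_*\delta$ for some $\delta\in\pi_i(Z_{>\sigma})$, where $\iota:Z_{>\sigma}\to Z^\alpha_\sigma$ is the inclusion.

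Adding $\beta$ changes the left-hand side on $e_\sigma$ by $2\beta$, because $\psi$ has degree 2 on $e_\sigma$.
It changes the right-hand side by $\varphi_*\beta$.
Adding $\gamma$ changes the right-hand side by $\gamma$, because $h'+\beta$ has degree 1 on $e_\sigma$.
Thus
$$o(\beta,\gamma)=\iota_*\big(\delta-(\varphi_*-2)\beta-\gamma\big).$$
This is zero for some $\beta$ and some $\gamma\in G$.
\end{proof}

\begin{proof}[Proof that the list is computable]
We store a stage as a simplicial complex with subcomplexes $Z_\tau$ and a PL self-map.
A cell is attached by taking the simplicial mapping cone of a simplicial representative of the attaching map \cite[proof of Theorem 2C.5]{Ha02}.
This changes the stage only by an admissible homotopy equivalence.

For a finite simply connected simplicial complex one can compute each homotopy group, together with simplicial maps representing its generators \cite{Br57, FFWZ}; see also \cite[\S2.1]{MW}.
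The Hurewicz images of the generators are computed by linear algebra.
To find the image under $\varphi_*$ of a generator $u$, we search through all integer combinations of the generators and all simplicial homotopies, until we meet a homotopy between $\varphi u$ and one of the combinations.
Then $A$ and $G$ are found by linear algebra over $\Z$.
The extension $\varphi^\alpha$ is known to exist, and its degree is computable.
So it is also found by exhaustive search, using relative simplicial approximation.
\end{proof}

\section{Proof of Theorem \ref{t:dual}.a}\label{s:suf}

Let $X$ be an $n$-dual of $K$.
We glue $K$ and $X$ into a space homotopy equivalent to $S^n$, in which $X$ is the `complement' to $K$.
Then we turn this space into a genuine sphere, one face of $K$ at a time.

For a face $\sigma$ of $K$ with link $\Lk\sigma$ (so that $\Lk\emptyset=K$) define a subspace of the join $K*X$ by
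$$Y_\sigma:=\bigcup_{\alpha\in\Lk\sigma}\alpha*X_{\sigma\cup\alpha}.$$
The term for $\alpha=\emptyset$ is $X_\sigma$. Let $Y:=Y_\emptyset$.

\begin{lemma}\label{l:sphere}
(a) $Y_\sigma$ is homotopy equivalent to $S^{n-|\sigma|}$.

(b) A generator of $H_n(Y)$ has coefficient $\pm1$ on every cell $\sigma*e_\sigma$.
\end{lemma}

\begin{proof}
(a) Collapse the cone over $\Lk\sigma$ whose vertex is the base point of $X$.
The other cells of $Y_\sigma$ are $\alpha*e_\rho$, where $\rho\supset\sigma$ and $\alpha\subset\rho-\sigma$.
Such a cell has dimension $|\alpha|+n-|\rho|\ge2$, so the quotient is simply connected.
Filter its reduced chain complex by $|\rho|$.
The cells with a fixed $\rho$ give the augmented chain complex of the simplex $\rho-\sigma$.
This is acyclic unless $\rho=\sigma$, when there is the single cell $e_\sigma$.
So $Y_\sigma$ has the homology of $S^{n-|\sigma|}$, and (a) follows.

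(b) The cells $\sigma*e_\sigma$ are all the $n$-cells of $Y$, and there are no cells of higher dimension.
Let $\tau\supset\sigma$ and $|\tau|=|\sigma|+1$.
The cell $\sigma*e_\tau$ occurs in the boundaries of exactly two $n$-cells, $\sigma*e_\sigma$ and $\tau*e_\tau$, both times with coefficient $\pm1$.
So all the coefficients of an $n$-cycle have the same absolute value.
\end{proof}

From now on we replace $X$ and its subcomplexes $X_\sigma$ by simplicial models, as in \S\ref{s:alg}.
Let $P$ be the cone over $K$ with a new vertex $\infty$, and write $\sigma\infty:=\sigma\cup\{\infty\}$.
Sending $X$ to $\infty$ defines a simplicial map $Y\to P$.

A {\it framed} manifold is a compact manifold with a trivialization of its stable normal bundle.
Bordism groups of framed manifolds mapped to a space are its unreduced stable homotopy groups.

A {\bf dissection} is a closed framed $n$-manifold $M$, together with subpolyhedra $M_\rho\subset M$ indexed by the non-empty faces $\rho$ of $P$, and a map $g:M_\infty\to X$, such that

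$\bullet$ $M_\rho$ is a compact $(n+1-|\rho|)$-manifold with boundary $\bigcup_{\rho'\supsetneq\rho}M_{\rho'}$;

$\bullet$ $M$ is the disjoint union of the interiors of the manifolds $M_\rho$;

$\bullet$ $g$ maps $Q_\sigma:=M_{\sigma\infty}$ to $X_\sigma$, for every face $\sigma$ of $K$.

Each $M_\rho$ is framed as a part of an iterated boundary.
Observe that $\dim Q_\sigma=n-|\sigma|$.
Put
$$N_\sigma:=\bigcup_{\sigma\subsetneq\tau\in K}M_\tau.$$
Then $N_\sigma\cup Q_\sigma$ is $\partial M_\sigma$ for $\sigma\ne\emptyset$, and is $M$ for $\sigma=\emptyset$.
The two parts are manifolds meeting along their common boundary.

\begin{lemma}\label{l:ext}
Take a dissection and a non-empty face $\sigma$ of $K$.
Let $V_{\sigma\infty}$ be a framed bordism over $X_\sigma$, relative to the boundary, from $Q_\sigma$ to a manifold $Q'_\sigma$.
Let $M'_\sigma$ and $V_\sigma$ be framed manifolds with
$$\partial M'_\sigma=N_\sigma\cup Q'_\sigma\quad\text{and}\quad\partial V_\sigma=M_\sigma\cup(N_\sigma\times I)\cup V_{\sigma\infty}\cup M'_\sigma.$$
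Then $M'_\sigma$ and $Q'_\sigma$ are the corresponding pieces of a dissection of a manifold $M'$ framed bordant to $M$, in which the pieces $M_\rho$ for $\rho\not\subset\sigma\infty$, and the maps on them, are unchanged.
\end{lemma}

\begin{proof}
We define manifolds $V_\rho$ and $M'_\rho$ for all $\rho$ so that
$\partial V_\rho=M_\rho\cup M'_\rho\cup\bigcup_{\rho'\supsetneq\rho}V_{\rho'}$.
They are given for $\rho=\sigma$ and $\rho=\sigma\infty$.
For $\rho\not\subset\sigma\infty$ let $V_\rho:=M_\rho\times I$ and $M'_\rho:=M_\rho\times1$.
For the other $\rho$ use descending induction on $|\rho|$.
The union
$$R:=M_\rho\cup\bigcup_{\rho'\supsetneq\rho}V_{\rho'}$$
is a framed manifold with boundary $\bigcup_{\rho'\supsetneq\rho}M'_{\rho'}$.
Indeed, its pieces meet like the faces of a simplex, so $R$ is the total space of a mock bundle over a horn, with some blocks empty \cite[II.1.2]{BRS}.
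Let $V_\rho:=R\times I$, with $R=R\times0$, and let $M'_\rho:=R\times1\cup\partial R\times I$.
Pull back from $R$ the framing and, if $\infty\in\rho$, the map to $X$.
By the same gluing result the union of all $V_\rho$ is a framed bordism from $M$ to the union $M'$ of all $M'_\rho$.
\end{proof}

\begin{lemma}[proved in \S\ref{s:sur}]\label{l:sur}
Let $m\ge2$, and let $L=N\cup Q$ be a closed framed $m$-manifold which bounds a framed manifold.
Here $N$ and $Q$ are $m$-manifolds meeting along their common boundary.
For $m\le4$ assume that $N$ is a union of handles of index at most $m-3$ (possibly $N=\emptyset$).
Let $g:Q\to C$ be a map to a finite simply connected complex.
Assume that $L^+:=N\cup_{g|_{\partial N}}C$ is homotopy equivalent to $S^m$, and that $\mathrm{id}\cup g:L\to L^+$ has degree $\pm1$.

Then $(Q,g)$ is framed bordant over $C$, relative to the boundary, to a pair $(Q',g')$ such that $g'$ is a homotopy equivalence and $N\cup Q'$ is a PL sphere.
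\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:dual}.a modulo Lemma \ref{l:sur}]
{\it The initial dissection.}
Let $M:=S^n$, framed as the boundary of a ball.
By Lemma \ref{l:sphere}.a there is a simplicial homotopy equivalence $M\to Y$.
Let $M_\rho$ be the preimage under $M\to Y\to P$ of the dual cone of $\rho$, i.e., of the set of points at which the barycentric coordinates corresponding to all the vertices of $\rho$ are maximal.
These preimages are manifolds with the required boundaries \cite[\S5]{Co67}.
Let $g$ be the $X$-coordinate in the join $K*X$.
On $Q_\sigma$ the barycentric coordinates corresponding to $\sigma\infty$ are positive, so $g(Q_\sigma)\subset X_\sigma$.
We obtain a dissection.

Let $\sigma$ be a maximal face of $K$.
Over the interior of $\sigma\infty$ the map $M\to Y$ is the product of $g:Q_\sigma\to X_\sigma\simeq S^{n-|\sigma|}$ and the identity map of an open simplex.
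So by Lemma \ref{l:sphere}.b
$$\text{$g:Q_\sigma\to X_\sigma$ has degree $\pm1$ for every maximal face $\sigma$.}\eqno(1)$$

Call a non-empty face $\sigma$ {\it good} if $M_\sigma$ is a PL ball and $g:Q_\sigma\to X_\sigma$ is a homotopy equivalence.
We treat the faces of $K$ one by one, in the order of non-increasing size, and make each non-empty face good by Lemma \ref{l:ext}.
This does not change $M_\tau$ and $Q_\tau$ for the faces $\tau$ treated earlier, nor for the other maximal faces.
The manifold $M$ remains a framed boundary.

\smallskip
{\it Verification of the assumptions of Lemma \ref{l:sur}.}
Let $\sigma$ be the next face (possibly empty), so that all $\tau\supsetneq\sigma$ are good.
Take
$$m:=n-|\sigma|,\quad N:=N_\sigma,\quad Q:=Q_\sigma,\quad C:=X_\sigma.$$
The manifold $L=N\cup Q$ is $\partial M_\sigma$ or $M$, so it is a framed boundary.

We have $\dim\Lk\sigma\le k-|\sigma|\le m-3$.
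So $N=\emptyset$ for $m=2$, and $N$ is a disjoint union of balls for $m=3$.
For $m=4$ it is a union of 4-balls glued along disjoint 3-balls in their boundaries, and so a union of 0- and 1-handles.

Let us prove that $L^+\simeq Y_\sigma$.
Replace $C$ in $L^+$ by the mapping cylinder of $g|_{\partial N}$.
Cover the result by this cylinder and the balls $M_\tau$, where $\tau\supset\sigma$ and $|\tau|=|\sigma|+1$.
Cover $Y_\sigma$ by the preimages of the dual cones of the vertices of $\Lk\sigma*\infty$.
Both covers have nerve $\Lk\sigma*\infty$. Their intersections are as follows.

$\bullet$ For a non-empty face $\alpha$ of $\Lk\sigma$ both intersections are contractible.

$\bullet$ For a face $\alpha\infty$ the first intersection is $Q_{\sigma\cup\alpha}$, or the cylinder if $\alpha=\emptyset$.
It is mapped to $X_{\sigma\cup\alpha}$ by a homotopy equivalence, namely by $g$ or by the retraction of the cylinder.
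The second intersection is also mapped to $X_{\sigma\cup\alpha}$ by a homotopy equivalence, namely by the $X$-coordinate.

These maps commute with the inclusions.
So $L^+$ and $Y_\sigma$ are homotopy equivalent to the homotopy colimit of the same diagram.
Hence $L^+\simeq S^m$ by Lemma \ref{l:sphere}.a.

If $\sigma$ is maximal, then $L\to L^+$ has degree $\pm1$ by (1).
Otherwise $N\ne\emptyset$.
Then the image of the fundamental class of $L$ goes to a generator of $H_m(L^+,L^+-x)\cong\Z$ for $x\in\Int N$.
So the degree is again $\pm1$.

Thus Lemma \ref{l:sur} gives a bordism $V$ over $X_\sigma$ from $(Q,g)$ to a pair $(Q',g')$.

\smallskip
{\it Making a non-empty face $\sigma$ good.}
We suppress the collars $N\times I$ and $\partial N\times I$ from the notation.
The framed manifold $U:=M_\sigma\cup_QV$ has boundary $N\cup Q'\cong S^m$.
Take an $m$-ball $E\subset\Int Q'$.
We may assume that $g'$ is constant on $E$.
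Then $\partial U-\Int E$ is an $m$-ball containing $N$.
Its collar $B$ in $U$ is an $(m+1)$-ball, and
$$\partial B=N\cup Q'',\quad\text{where}\quad Q''=(Q'-\Int E)\cup E'\quad\text{for an $m$-ball $E'$.}$$
The closure of $U-B$ is a framed bordism from $E$ to $E'$ relative to the boundary.
Map it to the point $g'(E)$, and attach it to $V$ along $E$.
We obtain a framed bordism $V_{\sigma\infty}$ over $X_\sigma$ from $Q$ to $Q''$.
The map $Q''\to X_\sigma$ is still a homotopy equivalence.

The closed framed manifold $M_\sigma\cup V_{\sigma\infty}\cup B$ is the double of $U$.
So it bounds $V_\sigma:=U\times I$.
By Lemma \ref{l:ext} for $M'_\sigma=B$ and $Q'_\sigma=Q''$ we obtain a dissection in which $\sigma$ is good.

\smallskip
{\it The embedding.}
The last face is $\sigma=\emptyset$.
For it Lemma \ref{l:sur} gives a PL $n$-sphere containing the union $N_\emptyset$ of the balls $M_\tau$, $\emptyset\ne\tau\in K$.
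The dual cone $D_\tau$ of $\tau$ in $K$ is the cone over $\bigcup_{\tau'\supsetneq\tau}D_{\tau'}$.
We embed $D_\tau$ into $M_\tau$ by descending induction on $|\tau|$.
The base of the cone is already embedded into $N_\tau\subset\partial M_\tau$.
Extend this embedding conically, regarding the ball $M_\tau$ as the cone over its boundary.
The interiors of the balls are pairwise disjoint, so we obtain an embedding $K\to S^n$.
It misses a point because $k<n$.
\end{proof}

\section{Proof of Lemma \ref{l:sur}}\label{s:sur}

\begin{proof}[Proof for $N=\emptyset$]
Here $C\simeq S^m$.
The bordism class of a closed framed $m$-manifold over $S^m$ is determined by the degree and by the framed bordism class of the manifold.
So $(Q,g)$ is bordant to a homotopy equivalence $S^m\to C$.
\end{proof}

\begin{proof}[Proof for $m\ge5$]
We use the fundamental theorem of simply connected surgery \cite[II.1]{Br72}; for the PL case see \cite[\S3, \S13A]{Wa70}.
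{\it Take a degree one normal map from an $m$-manifold, $m\ge5$, to a simply connected finite Poincar\'e pair, which is a homotopy equivalence on the boundary.
It is normally bordant, relative to the boundary, to a homotopy equivalence if and only if its surgery obstruction vanishes.
The obstruction is invariant under normal bordism and additive under gluing along the boundary.}

Since $L^+\simeq S^m$ and $N$ is a manifold, $(C,\partial N)$ is a Poincar\'e pair, and $g:(Q,\partial Q)\to(C,\partial N)$ has degree one for a suitable orientation \cite[I.3.2]{Br72}.
(Here $C$ is replaced by a mapping cylinder.)
The framing makes $g$ a normal map, with the trivial bundle over $C$.
By additivity its obstruction equals that of $L\to L^+$.
The latter is zero by the case $N=\emptyset$ applied to $L\to L^+$.
So $g$ is bordant to a homotopy equivalence $g':Q'\to C$.
Then $N\cup Q'\to L^+$ is a homotopy equivalence.
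So $N\cup Q'$ is a PL sphere by the PL Poincar\'e theorem in dimensions at least 5.
\end{proof}

\begin{proof}[Proof for $m\in\{3,4\}$ and $N\ne\emptyset$]
We have $H_i(L^+,C)\cong H_i(N,\partial N)\cong H^{m-i}(N)$.
Hence $\widetilde H_i(C)\cong\widetilde H^{m-1-i}(N)$.
So, up to homotopy, $C$ is a wedge of 2-spheres for $m=3$, and a wedge of 2- and 3-spheres for $m=4$.
We need two facts about such wedges.
They follow from Hilton's theorem and the values of $\pi_3(S^2)$, $\pi_4(S^2)$, $\pi_4(S^3)$.

(i) The map from $\pi_m(C)$ to the reduced stable group $\pi^s_m(C)$ is onto.

(ii) The kernel of $\pi_3(C)\to\pi_3^s(C)$ is generated by Whitehead products of elements of $\pi_2(C)$.

\smallskip
{\it Construction of $Q'$.}
Since $C$ is simply connected, framed surgeries over $C$ make $Q$ connected and, for $m=4$, simply connected.
Then the same holds for $L$.
Join the components of $N$ by the least possible number of 1-handles lying in $Q$.
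We obtain a connected manifold $N_1$.
It is a ball for $m=3$, and a regular neighborhood of a graph for $m=4$.
Homotopic embeddings of a graph into a 4-manifold are ambient isotopic.
So in both cases $N_1$ lies in the interior of an $m$-ball $D\subset L$.
Regard $D$ as a part of the framed sphere $S^m=\partial(D\times I)$, and let
$$Q':=S^m-\Int N,\qquad Q'_1:=S^m-\Int N_1.$$

{\it Extension of $g|_{\partial N_1}$ to $Q_1'$.}
The framed manifold $\partial N_1$, mapped to $C$ by $g$, bounds $L-\Int N_1$ over $C$.
For $m=3$ it follows that the 2-sphere $\partial N_1$ is null-homologous, and so null-homotopic, in $C$.
Hence $g$ extends to the ball $Q_1'$.

Let $m=4$. Graphs in $S^4$ are unknotted, so $Q_1'$ is a boundary connected sum of copies of $D^2\times S^2$.
It is homotopy equivalent to the wedge of the belt spheres $s_j$ of the 1-handles, in a handle decomposition of $N_1$ with one 0-handle.
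The classes $g_*s_j$ form a basis of $\pi_2(C)=H_2(C)\cong H_3(N,\partial N)$.
Up to homotopy, $\partial N_1$ is obtained from a wedge of circles $a_j$ and the spheres $s_j$ by attaching a 3-cell along the sum $\sum_j\pm[a_j,s_j]$ of Whitehead products.

Take a map $g_0:Q_1'\to C$ homotopic to $g$ on every $s_j$.
Since $C$ is simply connected, $g$ and $g_0$ are homotopic on the 2-skeleton of $\partial N_1$.
A choice of homotopy gives a difference element $\delta\in\pi_3(C)$ on the 3-cell.
Both $(\partial N_1,g)$ and $(\partial N_1,g_0)$ are framed boundaries over $C$, so $\delta$ is stably trivial.
Changing the homotopy on $a_j$ by $v\in\pi_2(C)$ changes $\delta$ by $\pm[v,g_*s_j]$.
So by (ii) we can make $\delta=0$.
Thus $g|_{\partial N_1}$ is homotopic to $g_0|_{\partial N_1}$, and hence extends to $Q_1'$.

\smallskip
{\it Completion of the proof.}
This extension, together with $g$ on the added 1-handles, is a map $g':Q'\to C$ equal to $g$ on $\partial N$.
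Consider the closed framed manifold $Q\cup-Q'$ over $C$.
If we forget the map, it is framed bordant to $L\sqcup-S^m$, and so bounds.
Hence its class lies in the reduced group $\pi_m^s(C)$.
By (i) we can make this class zero by changing $g'$ on a ball in $\Int Q'$.
Then $(Q,g)$ and $(Q',g')$ are framed bordant relative to the boundary.

It follows that $S^m=N\cup Q'\to L^+$ has degree $\pm1$, and so is an isomorphism in homology.
By excision, so is $(S^m,Q')\to(L^+,C)$.
Hence $g'$ is an isomorphism in homology.
The manifold $Q'$ is simply connected by general position.
Therefore $g'$ is a homotopy equivalence.
\end{proof}

{\it A star indicates a book or an expository text.}

\end{document}
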